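\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{A Lefschetz theorem for subvarieties of very general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tS}{\widetilde S}

\begin{document}
\maketitle

\section{Introduction}

We prove a Lefschetz theorem, in every codimension, for the subvarieties of
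a very general complex hypersurface $X\subset\PP^N$ of degree $d$, where
$N\ge3$. We show that there is a constant $c=c(N)$ such that {\em every
positive dimensional subvariety of $X$ of degree at most $d(d-c)$ is the
intersection of $X$ with a subvariety of $\PP^N$}. In fact, for $s\le d-c$
and $k\ge1$, intersection with $X$ is a bijection from the
$(k+1)$-dimensional subvarieties of $\PP^N$ of degree $s$ to the
$k$-dimensional subvarieties of $X$ of degree $sd$. This range is optimal up
to the value of $c$, since the bijection fails for $s=d$.

The problem goes back to Griffiths and Harris \cite{GH}. The strongest of
their conjectures on a very general threefold of degree $d\ge6$ in $\PP^4$
asserts that every curve on it is cut out by a surface. Voisin \cite{Vo}
found counterexamples (see also \cite{MRR}), which left the question of how
far the assertion holds. Wu \cite{Wu} proved it for curves of degree at most
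$2d-2$. The best result known to us is that of Chen and Yang \cite{CY}, who
treat subvarieties of degree at most $sd$ when $s$ is fixed and $d$ is large
in terms of $s$ and $N$. Huang, Kadets and Martin \cite{HKM} have a result
of the same kind for the universal hypersurface. Here $s$ may be as large as
$d-c$. We also give a counterexample of degree $2d^2$ for every $N\ge4$. So
the least degree of a counterexample has order of growth exactly $d^2$. We
do not determine it more precisely than between $d(d-c)$ and $2d^2$, and our
constant $c$ is large.

The proof has two parts. A curve which lies on no threefold of bounded
degree is treated by comparing the genus bound of Clemens and Ein
\cite{Cl,Ein} with estimates of Castelnuovo--Halphen type; compare
\cite{CY}. For a curve on a threefold of bounded degree we need a
Noether--Lefschetz theorem. The threefold depends on $X$, it can be badly
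singular, and it need not meet $X$ transversally. We use Green's reduction
of such theorems to the surjectivity of multiplication maps \cite{Gr},
Joshi's treatment of base points and singular members by blowing up
\cite{Jo}, and the extension of line bundles to a formal neighbourhood, as
in Ravindra and Srinivas \cite{RS}. In our situation the multiplication maps
need not be surjective. We show that the resulting obstructions disappear
after a bounded number of modifications of the threefold.

Section~\ref{prelim} lists the results we quote and constructs suitable
models of the threefold. In Section~\ref{machine} we extend line bundles to
the formal neighbourhood of the surface cut out by $X$. In
Section~\ref{algebraization} we turn formal divisors into surfaces. The
theorem for curves, Theorem~\ref{main}, is proved in Section~\ref{curves}.
The last section contains the bijection in all dimensions,
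Theorem~\ref{bijection}, and the examples which limit its range.

\section{Conventions and preliminaries}\label{prelim}

We work over $\C$. Varieties, including curves and surfaces, are reduced and
irreducible. Fix $N\ge3$. All constants may depend on $N$. We write $R_j$
for the space of forms of degree $j$ on $\PP^N$, and $h_V$ for the Hilbert
function of $V\subset\PP^N$. On any variety mapping to $\PP^N$, the pull
back of the hyperplane class is denoted by $H$.

Throughout, $X$ is the zero scheme of a form $f\in R_d$ whose coefficients
are algebraically independent over $\Q$. This is what very general means
below. A subvariety $Z\subset X$ is {\em cut out} by a variety
$T\not\subset X$ if $X\cdot T=Z$ as cycles.

Besides the Kawamata--Viehweg vanishing theorem (see \cite{La}), we use the
following facts.

\begin{description}
\item[(A)] (Clemens, Ein \cite{Cl,Ein}.) If $\Gamma\to X$ is a nonconstant
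map from a smooth projective curve of genus $g$, then
$2g-2\ge(d-2N)\,H\cdot\Gamma$. In particular $X$ contains no positive
dimensional subvariety of degree less than $d-2N$.

\item[(B)] (Chardin and Philippon \cite{CP}.) Let $V\subset\PP^N$ be a
$k$-dimensional irreducible component of the zero locus of a set of forms of
degree $n$. Then
\[
 h_V(j)\ge\deg V\cdot\binom{j-Nn+k}{k}\qquad\text{for } j\ge Nn.
\]
If $V$ is a curve of geometric genus $g$, comparison with the Hilbert
polynomial gives $2g-2\le2(Nn-1)\deg V$.

\item[(C)] A variety of degree $s$ in $\PP^N$ is the common zero set of the
forms of degree $s$ which vanish on it. (Use cones.)

\item[(D)] (Macaulay, Gotzmann \cite{Go}.) An ideal sheaf of colength at
most $r$ on $\PP^N$ is $r$-regular. Let $W\subset R_d$ have codimension at
most $r\le d$. Then the codimension of $W\cdot R_i$ decreases strictly with
$i$ until it becomes constant. Consequently the ideal sheaf $\fw$ generated
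by $W$ has colength at most $r$, and $W\cdot R_r=H^0(\fw(d+r))$.

\item[(E)] (See Sakai \cite{Sa}.) On a normal projective surface we use
Mumford's rational pull back and intersection numbers of Weil divisors.
Distinct curves intersect nonnegatively and the Hodge index theorem holds. A
curve $\Gamma$ of geometric genus $g$ satisfies
$2g-2\le K\cdot\Gamma+\Gamma^2$. On a smooth projective surface,
$H^1(-\lceil A\rceil)=0$ for every nef and big $\Q$-divisor $A$.

\item[(F)] (Hironaka and Matsumura \cite[2.7, 3.3]{HM}.) Let $V\to\PP^3$ be
a surjective morphism from a projective variety. Every formal rational
function on $V$ along the preimage of a plane is a rational function on $V$.
\end{description}

Until the end of Section~\ref{algebraization}, $Q_0\subset\PP^N$ is a
threefold not contained in $X$. Let $Q$ be its normalization and let $Y$ be
the divisor of $f$ on $Q$. The following definition measures how special $X$
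is with respect to $Q_0$.

\begin{defn}
A {\em model} is a triple $(K,\fa,\pi)$, where
\begin{enumerate}
\item $K\subset\C$ is an algebraically closed field of finite transcendence
degree over $\Q$, over which $Q_0$ is defined;
\item $\fa\subset\cO_{\PP^N}$ is an ideal sheaf of finite colength, defined
over $K$, such that $f\in\Lambda:=H^0(\fa(d))$;
\item $\pi:\tQ\to Q$ is a projective resolution defined over $K$, whose
exceptional locus is a simple normal crossing divisor $E$, and
$\fa\cO_{\tQ}=\cO(-F)$ for an effective divisor $F$.
\end{enumerate}
The {\em size} of the model is the transcendence degree of $K$. The model
$(K',\fa',\pi')$ {\em dominates} $(K,\fa,\pi)$ if $K\subset K'$,
$\fa'\subset\fa$ and $\pi'$ factors through $\pi$.
\end{defn}

Consider a model of size at most $r$, where $1\le r<d$. For a complex point
$y$ of a variety defined over $K$, we call the smallest closed subvariety
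defined over $K$ and containing $y$ the {\em locus} of $y$. The point $y$ is
a smooth point of its locus. Let $B$ be the locus of $f$ in $R_d$, and put
\[
 W=T_fB\subset\Lambda.
\]
The codimension of $W$ in $R_d$ is at most $r$. If $\fa$ has colength
$\ell$, then $\Lambda$ has codimension at least $\min(\ell,d+1)$. Hence
\begin{equation}\label{colength}
 \operatorname{colength}(\fa)\le\text{size of the model}\le r.
\end{equation}
By (D), the divisor $L_0=rH-F$ on $\tQ$ is base point free. So
\[
 L=dH-F=L_0+(d-r)H
\]
is base point free and big. Each $g\in\Lambda$ gives a section $\tilde g$ of
$L$, and these sections generate $L$. Let $\tY$ be the divisor of
$\tilde f$.

\begin{defn}
The model is {\em transverse} if, for every point $y\in\tY$ with locus
$Z\subset\tQ$, the differential of $\tilde f$ at $y$ is nonzero on $T_yZ$.
\end{defn}

\begin{lemma}\label{transverse}
On a transverse model the following hold.
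\begin{enumerate}
\item $\tY$ is smooth and irreducible, and meets each component of $E$
transversally.
\item $Y\cap\pi(E)$ is finite.
\item The sections $\tilde g$, for $g\in W$, have no common zero on $\tY$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subvariety defined over $K$ contains the locus of each of its points. So
$\tY$ is smooth and transverse to each component of $E$. It is connected
because $L$ is nef and big. This proves (1).

If $Y$ contained a curve of $\pi(E)$, then $f$ would vanish on a component
of $E$ mapping onto this curve. That component is not in $F$, which lies
over a finite set. So it would lie in $\tY$, contrary to (1).

For (3), suppose that $y\in\tY$ is a common zero, and let $Z$ be its locus.
The locus of $(f,y)$ in $B\times\tQ$ dominates $Z$. By generic smoothness,
each $v\in T_yZ$ lifts to a tangent vector $(g,v)$ of this locus, with
$g\in W$. Differentiating the relation $\tilde f(y)=0$ gives
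$\tilde g(y)+d\tilde f(v)=0$. Thus $d\tilde f$ vanishes on $T_yZ$, a
contradiction.
\end{proof}

\begin{propose}\label{models}
If $d\ge4r+4$, every model of size at most $r$ is dominated by a transverse
model of size at most $4r$.
\end{propose}

\begin{proof}
Suppose that $(K,\fa,\pi)$ has size at most $4r$, and that transversality
fails at a point $y$ with locus $Z$. Let $\varphi:\tQ\to\PP(\Lambda^*)$ be
the morphism defined by $\Lambda$, and put $t=\dim\varphi(Z)\le3$. The
algebraic closure $K'$ of $K(\varphi(y))$ has transcendence degree $t$ over
$K$.

For a local section $u$ of $\fa$, let $\tilde u$ be its pull back to $\tQ$
divided by an equation of $F$. The conditions
\[
 \tilde u(y)=0,\qquad d\tilde u|_{T_yZ}=0
\]
define an ideal sheaf $\fa'\subset\fa$ of colength at most $4r+4\le d$, and
$f\in H^0(\fa'(d))$. The differential of $\varphi$ maps $T_yZ$ onto the
tangent space of $\varphi(Z)$ at $\varphi(y)$. Therefore $H^0(\fa'(d))$
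consists of the elements of $\Lambda$ which vanish on the projective tangent
space of $\varphi(Z)$ at this point. It has codimension $t+1$ in $\Lambda$
and is defined over $K'$. By (D), $\fa'$ is defined over $K'$, and its
colength exceeds that of $\fa$ by $t+1$. A further resolution over $K'$
gives a model $(K',\fa',\pi')$ dominating $(K,\fa,\pi)$.

This step raises the size by at most $3$, and it lowers the difference
between the size and the colength by $1$. The difference is initially at
most $r$, and it stays nonnegative by (\ref{colength}). So we reach a
transverse model in at most $r$ steps.
\end{proof}

\section{The formal extension of line bundles}\label{machine}

For a transverse model, write $\tY_j$ for the subscheme $\tilde f^{\,j}=0$
of $\tQ$, and $\fQ$ for the formal completion of $\tQ$ along $\tY$.

\begin{propose}\label{formal}
For every $r_0\ge1$ there is an integer $r_1$ such that the following holds
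for all $d$ sufficiently large in terms of $r_0$. If $Q_0$ is defined over a
field of transcendence degree at most $r_0$, then it has a transverse model
of size at most $r_1$ on which every line bundle on $\tY$ extends to $\fQ$.
\end{propose}

\begin{proof}
On any transverse model, the obstruction to extending a line bundle from
$\tY_j$ to $\tY_{j+1}$ lies in
\[
 H^2(\tY,-jL)=H^0(\tY,K_{\tY}+jL)^*.
\]
By Lemmas~\ref{killed} and~\ref{multiplication} below, it is zero if
$j\ge4$, and for every $j\ge1$ it vanishes on the subspace
$H^0(\tY,K_{\tY}+jL-2F)$. We remove the obstructions for $j\le3$ by changing
the model.

Let $(K,\fa,\pi)$ be transverse of size at most $r$. By (\ref{colength}),
$\fa^3$ has colength at most $r(3r)^N$. The ideal sheaf $\fa^3+(f)$ depends
only on the class of $f$ modulo $H^0(\fa^3(d))$. So it is defined over an
extension of $K$ of transcendence degree at most $r(3r)^N$. By
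Proposition~\ref{models}, there is a transverse model $(K',\fa',\pi')$
dominating $(K,\fa,\pi)$, of size at most $4(r+r(3r)^N)$, with
\[
 \fa'\subset\fa^3+(f).
\]
We mark the objects of this model with a prime, and omit pull backs from the
notation. We have $F'\ge F$. Near a point of $\tY'$, let $a$ and $a'$ be
equations of $F$ and $F'$. Then $a'\in(a^3,f)=(a^3,a'\tilde f')$, and
$\tilde f'$ vanishes at the point. Hence $a'\in(a^3)$. Thus $F'\ge3F$ near
$\tY'$, and so
\begin{equation}\label{inclusion}
 H^0(\tY',K_{\tY'}+jL')\subset H^0(\tY',K_{\tY'}+jL-2F)
 =H^0(\tY,K_{\tY}+jL-2F).
\end{equation}
The morphism $\tQ'\to\tQ$ maps $\tY'_j$ to $\tY_j$ for every $j$.
Obstruction classes are functorial, and the induced map
$H^2(\tY,-jL)\to H^2(\tY',-jL')$ is dual to the inclusion of spaces of
sections. So (\ref{inclusion}) shows that the pull back to $\tY'_j$ of any
line bundle on $\tY_j$ extends to $\tY'_{j+1}$.

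Now start with a model having $\fa=\cO$, make it transverse by
Proposition~\ref{models}, and apply the above construction three times. The
size of the last model is bounded in terms of $r_0$. A line bundle pulled
back from the surface $\tY$ of the first transverse model extends to the
scheme $\tY_4$ of the last. It then extends to $\fQ$, because all further
obstructions vanish.

On the last model, an arbitrary line bundle on $\tY$ differs from such a
pull back by a divisor supported on $\tY\cap E$. For each component $E_i$ of
$E$, the intersection $\tY\cap E_i$ is smooth, so its irreducible components
are disjoint. Each of them is therefore cut on $\tY$ by a connected
component of the formal completion of $E_i$, which is a Cartier divisor on
$\fQ$. This proves the proposition.
\end{proof}

In the next two lemmas the model is transverse of size at most $r$, and
$d\ge3r+4$.

\begin{lemma}\label{killed}
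Let $j\ge1$, and let $o\in H^2(\tY,-jL)$ be the obstruction to extending a
line bundle $\cL$ from $\tY_j$ to $\tY_{j+1}$. Then $\tilde g\,o=0$ in
$H^2(\tY,-(j-1)L)$ for every $g\in W$. Equivalently, $o$ vanishes on
$W\cdot H^0(\tY,K_{\tY}+(j-1)L)$.
\end{lemma}

\begin{proof}
The scheme $\tY_j$ is the fibre over $f$ of a family over $B$ which is
defined over $K$. The bundle $\cL$ is defined over a finitely generated
extension of $K(f)$. So it spreads out over a $K$-variety $B'$ dominating
$B$, and $B'\to B$ is smooth at the point corresponding to $\cL$. Every
$g\in W$ lifts to a tangent vector of $B'$ there. Hence $\cL$ extends to
\[
 \tY_j^\epsilon=\{(\tilde f+\epsilon\tilde g)^j=0\}\subset
 \tQ\times\operatorname{Spec}\C[\epsilon]/(\epsilon^2).
\]
On this scheme $\tilde f^{\,j}=-j\epsilon\tilde g\tilde f^{\,j-1}$, and
therefore $\tilde f^{\,j+1}=0$. We get a morphism
$\tY_j^\epsilon\to\tY_{j+1}$ of square zero extensions of $\tY_j$. The
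induced map of ideals is the composite
\[
 \cO_{\tY}(-jL)\xrightarrow{\ -j\tilde g\ }\cO_{\tY}(-(j-1)L)
 \hookrightarrow\cO_{\tY_j}.
\]
It follows that $\tilde g\,o$ maps to zero in $H^2(\cO_{\tY_j})$. This is
the assertion if $j=1$.

If $j\ge2$, then $H^2(\tQ,-(j-1)L)=0$, so $H^1(\cO_{\tQ})$ surjects onto
$H^1(\cO_{\tY_{j-1}})$. Then so does $H^1(\cO_{\tY_j})$. Therefore
$H^2(\tY,-(j-1)L)$ injects into $H^2(\cO_{\tY_j})$, and $\tilde g\,o=0$.
\end{proof}

\begin{lemma}\label{multiplication}
For $j\ge1$, the subspace $W\cdot H^0(\tY,K_{\tY}+(j-1)L)$ of
$H^0(\tY,K_{\tY}+jL)$ contains $H^0(\tY,K_{\tY}+jL-2F)$. For $j\ge4$ it is
the whole space.
\end{lemma}

\begin{proof}
Let $V$ be a base point free space of sections of a divisor $A$ on $\tY$.
The Koszul complex of three general elements of $V$ shows that
\begin{equation}\label{koszul}
 V\cdot H^0(D-A)=H^0(D)\quad\text{if}\quad H^1(D-2A)=H^2(D-3A)=0.
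\end{equation}
Take $V=W$, $A=L$ and $D=K_{\tY}+jL$. By Lemma~\ref{transverse}(3) and the
vanishing theorem, we get the assertion for $j\ge4$.

For the first assertion put $M=K_{\tY}+(j-1)L$, the restriction of
$K_{\tQ}+jL$. We compute products inside $H^0(\tY,M+dH)$. Let
$G=K_{\tQ}+jL-rH$. Since
\[
 G-3H=K_{\tQ}+(j-1)L+L_0+(d-2r-3)H,
\]
the divisors $G+iH$ have no higher cohomology for $i\ge-3$. The Koszul
complex of $R_1$ then gives $R_i\cdot H^0(\tQ,G)=H^0(\tQ,G+iH)$ for
$i\ge0$. Also $H^1(\tQ,G+dH-L)=0$. So the image $U$ of $H^0(\tQ,G)$ in
$H^0(\tY,M-rH)$ satisfies
\[
 R_d\cdot U=H^0(\tY,M+(d-r)H).
\]
Let $\fw$ be the ideal sheaf generated by $W$, and let $V=H^0(\fw(r))$. By
(D),
\[
 W\cdot H^0(\tY,M)\supset W\cdot R_r\cdot U\supset V\cdot R_d\cdot U
 =V\cdot H^0(\tY,M+(d-r)H).
\]
By Lemma~\ref{transverse}(3), $\fw$ generates $\cO(-F)$ along $\tY$. Thus
$V$ gives a base point free space of sections of $L_0$ on $\tY$. Apply
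(\ref{koszul}) with $A=L_0$ and $D=M+dH-3F$. Its hypotheses hold because
\[
 D-3L_0=K_{\tY}+(j-1)L+(d-3r)H.
\]
We conclude that $V\cdot H^0(\tY,M+(d-r)H-2F)=H^0(\tY,D)$. As
$D=K_{\tY}+jL-2F$, this proves the lemma.
\end{proof}

\section{The algebraization of formal divisors}\label{algebraization}

In this section we fix a transverse model of size at most $r<d$ on which
every line bundle on $\tY$ extends to $\fQ$. Let $Y^\nu$ be the
normalization of $Y$, and let $\mu:\tY\to Y^\nu$ be the induced resolution.
By Lemma~\ref{transverse}, $Y^\circ=\tY\setminus E$ is the complement of a
finite set in $Y$, and also in $Y^\nu$. It lies in the smooth locus of $Q$.
We identify divisors on $Y^\circ$ with Weil divisors on $Y^\nu$.

For an effective divisor $\Gamma$ on $Y^\nu$, put
$Z_\Gamma=\lfloor\mu^*\Gamma\rfloor$. This is an effective divisor on $\tY$.
Since $jL=jL_0+j(d-r)H$, fact (E) gives
\begin{equation}\label{vanishing}
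 H^1(\tY,Z_\Gamma-jL)=0\quad\text{if $j\ge1$ and
 $(j(d-r)-1)H-\Gamma$ is nef.}
\end{equation}
In particular both $H^0$ and $H^1$ of $Z_\Gamma-jL$ vanish for large $j$.
Choose an extension $\cL_\Gamma$ of $\cO(Z_\Gamma)$ to $\fQ$. Filtering by
powers of $\tilde f$, we obtain, as $n\to\infty$,
\begin{equation}\label{count}
 \begin{split}
 h^0(\fQ,\cL_\Gamma(nL))
 &\ge\sum_{j\le n}\bigl(h^0(\tY,Z_\Gamma+jL)-h^1(\tY,Z_\Gamma+jL)\bigr)\\
 &=\sum_{j=0}^n\chi(\tY,Z_\Gamma+jL)+O(1).
 \end{split}
\end{equation}

\begin{propose}\label{algebraic}
Let $s$ be a section of a line bundle $\cL$ on $\fQ$ with $s|_{\tY}\ne0$,
and let $\Gamma$ be its divisor on $Y^\circ$. Then $\Gamma=S|_{Y^\circ}$ for
an effective Weil divisor $S$ on $Q$ which does not contain $Y$.
\end{propose}

\begin{proof}
We use induction on $H\cdot\Gamma$, the case $\Gamma=0$ being trivial. As in
the proof of Proposition~\ref{formal}, every divisor on $\tY$ supported on
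$E$ is cut by a formal Cartier divisor supported on $E$. So we may take
$\cL_\Gamma$ to be a twist of $\cL$ by such a formal divisor.

The section $\tilde f$ and three general sections of $L$ define a surjective
morphism $\tQ\to\PP^3$, under which $\tY$ is the preimage of a plane. By
(F), for each $s'\in H^0(\fQ,\cL_\Gamma(nL))$ the quotient $s'/s$ is a
rational section of $nL$ on $\tQ$. We claim that, for some $n$ and $s'$, it
has a pole along a prime divisor $S_1$ not contained in $E$.

Suppose not, and let $\widetilde\Gamma$ be the strict transform of $\Gamma$
on $\tY$. Then every $s'$ is divisible by $s$ along $Y^\circ$. So its
leading term, for the filtration by powers of $\tilde f$, vanishes on
$\widetilde\Gamma$. Hence
\[
 h^0(\fQ,\cL_\Gamma(nL))\le\sum_{j\le n}h^0(\tY,Z_\Gamma-\widetilde\Gamma+jL)
 =\sum_{j=0}^n\chi(\tY,Z_\Gamma-\widetilde\Gamma+jL)+O(n).
\]
Here we used that $L$ is base point free and big on the surface $\tY$, so
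that the higher cohomology is bounded for $j\ge0$. By Riemann--Roch, the sum
in (\ref{count}) exceeds this one by
$\frac12(L\cdot\widetilde\Gamma)n^2+O(n)$. Since
$L\cdot\widetilde\Gamma>0$, this is a contradiction, and the claim follows.

The complete local rings of $\tQ$ are factorial, and in them an equation of
$S_1$ is prime to an equation of $E$. Since $s'$ is regular, an equation of
$S_1$ divides $s$ at every point of $\tY$. In particular $S_1\ne\tY$, and
$s$ is a section of $\cL(-S_1)$. As such, its divisor on $Y^\circ$ is
$\Gamma-S_1|_{Y^\circ}$. This has smaller degree than $\Gamma$, because the
surface $\pi(S_1)$ meets the ample divisor $Y$ in a curve. We conclude by
induction.
\end{proof}

\begin{cor}\label{criterion}
Let $\Gamma$ be an effective divisor on $Y^\nu$.
\begin{enumerate}
\item On $Y^\circ$, the divisor $\Gamma$ is linearly equivalent to the
restriction of a Weil divisor on $Q$.
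\item If $(d-r-1)H-\Gamma$ is nef, then $\Gamma=S|_{Y^\circ}$ for an
effective Weil divisor $S$ on $Q$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{count}), $\cL_\Gamma(nL)$ has a nonzero section for some $n$. After
dividing by a power of $\tilde f$, and changing $n$, we may assume that it
is nonzero on $\tY$. Proposition~\ref{algebraic} gives (1). Under the
hypothesis of (2), the vanishing (\ref{vanishing}) holds for all $j\ge1$. So
the canonical section of $\cO(Z_\Gamma)$ extends to a section of
$\cL_\Gamma$, and Proposition~\ref{algebraic} applies again.
\end{proof}

\section{A Lefschetz theorem for curves}\label{curves}

\begin{thm}\label{main}
For each $N\ge3$ there is a constant $c$ such that, on a very general
hypersurface $X\subset\PP^N$ of degree $d$, every curve of degree at most
$d(d-c)$ is cut out by a surface.
\end{thm}

\begin{proof}
The statement is empty for $d\le c$, so we may assume that $d$ is large in
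terms of $N$. Let $C\subset X$ be a curve of least degree $e$ among those
which are not cut out by a surface. We may assume that $C$ exists and that
$e\le d^2$. By Proposition~\ref{threefold} below, $C$ lies on a threefold of
bounded degree. Proposition~\ref{bound} then gives $e>d(d-c)$.
\end{proof}

We keep this curve $C$ for the rest of the section. Put
\[
 n=\Bigl\lfloor\frac{d}{2000N^2}\Bigr\rfloor,\qquad M=Nn,\qquad
 m_0=100\,(2000N^2)^2.
\]

\begin{propose}\label{threefold}
The curve $C$ lies on a threefold $Q_0$ of degree $m\le m_0$, and
$e\ge n^2/96$.
\end{propose}

\begin{proof}
For $j=n$ and $j=2M$, consider the common zero locus of the forms of degree
$j$ vanishing on $C$. Choose irreducible components $V_j$ of these loci with
$C\subset V_{2M}\subset V_n$. Then
\begin{equation}\label{hilbert}
 h_{V_j}(j)=h_C(j)\le je+1\le2je.
\end{equation}
If $\dim V_n\ge4$, then $h_{V_n}(n)\ge n^4/24$, which contradicts
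(\ref{hilbert}) for large $d$. If $V_n$ is a threefold of degree $m$, a
birational projection into $\PP^4$ gives
\[
 h_{V_n}(n)\ge\sum_{0\le i<m,\ i\le n}\binom{n-i+3}{3}
 \ge\min(m,n/2)\,\frac{n^3}{48}.
\]
Together with (\ref{hilbert}) and $e\le d^2$, this gives both assertions.

It remains to exclude $\dim V_n\le2$. If $V_{2M}=C$, then (B) gives
$2g(C)-2\le4NMe$, contrary to (A). So we may assume that $V_{2M}=V_n$ is a
surface $S$, of degree $\sigma$ say. By (B) and (\ref{hilbert}) we have
$\sigma M^2/2\le4Me$, that is, $M\sigma\le8e$. By (B) again, the geometric
genus $p$ of a general hyperplane section of $S$ satisfies
$2p-2\le2(M-1)\sigma$. In particular $S\not\subset X$, by (A).

Let $\tS$ be the minimal resolution of the normalization of $S$. By the cone
theorem $K_{\tS}+3H$ is nef. Moreover
$(K_{\tS}+3H)\cdot H=2p-2+2\sigma\le2M\sigma$. So if a curve
$\Gamma\subset\tS$ lies in a member of $|tH|$, then
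\begin{equation}\label{canonical}
 K_{\tS}\cdot\Gamma\le2M\sigma t.
\end{equation}

Let $\Gamma\subset\tS$ be a curve mapping onto $C$, and put
$t=\lceil16e/\sigma\rceil$. Then $2M\le t\le17e/\sigma$. By (B),
\[
 h_S(t)>\sigma t^2/8\ge2te\ge h_C(t).
\]
Thus some form of degree $t$ vanishes on $C$ but not on $S$, and
(\ref{canonical}) gives $K_{\tS}\cdot\Gamma\le34Me$. By (A) and adjunction,
\[
 \Gamma^2\ge(d-36M)\,H\cdot\Gamma.
\]
So $\Gamma$ is nef, and $uH-\Gamma$ is not effective for $u=d-37M$. This
means that $h_S(u)=h_C(u)$. By (A) we have $ue\le2g(C)-2$, so Clifford's
theorem gives $h_C(u)\le ue/2+1$. Comparing with (B), we get
$\sigma(d-38M)^2\le de$. As $M\le d/2000$, it follows that
\begin{equation}\label{degree}
 e\le\sigma d<\tfrac{26}{25}\,e.
\end{equation}

Since $S$ does not cut out $C$, the effective cycle $X\cdot S-C$ has a
component $C'$, of degree $e'<e/25$. By the minimality of $e$, the curve
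$C'$ is cut out by a surface of degree $e'/d<\sigma$. By (C), some form of
degree $e'/d$ vanishes on $C'$ but not on $S$. Let $\Gamma'\subset\tS$ be a
curve mapping onto $C'$. The divisor of $f$ on $\tS$ contains
$\Gamma+\Gamma'$, so
$e'\le H\cdot\Gamma'\le\sigma d-e<\sigma d/25$. From (\ref{canonical}), the
bound $\sigma<\frac{26}{25}d$, and the Hodge index theorem, we obtain
\[
 K_{\tS}\cdot\Gamma'\le3M\,H\cdot\Gamma',\qquad
 \Gamma'^{\,2}\le\frac{(H\cdot\Gamma')^2}{\sigma}\le\frac d{25}\,H\cdot\Gamma'.
\]
Now (A) gives $d-2N\le3M+d/25$, which is false for large $d$.
\end{proof}

\begin{propose}\label{bound}
We have $e>d(d-c)$ for a constant $c$ depending only on $N$.
\end{propose}

\begin{proof}
By (A), the threefold $Q_0$ of Proposition~\ref{threefold} is not contained
in $X$. It is defined over the field generated by its Chow coordinates,
whose transcendence degree is bounded in terms of $N$. By
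Proposition~\ref{formal}, there is a model as in
Section~\ref{algebraization}, with $r$ depending only on $N$. Put
$\kappa=2N+m_0$. Lemma~\ref{nef} below shows that $C$ lifts birationally to
$Y^\nu$, and that $(e/d+\kappa)H-C$ is nef there.

Suppose that $e/d+\kappa\le d-r-1$. By Corollary~\ref{criterion}(2), we have
$C=S|_{Y^\circ}$ for an effective Weil divisor $S$ on $Q$. Its push forward
to $\PP^N$ is an effective $2$-cycle $S_0$ with $X\cdot S_0=C$. Every
component of $S_0$ meets $X$ in a curve, so $S_0$ is reduced and
irreducible. This contradicts the choice of $C$. Hence
$e>d(d-r-1-\kappa)$.
\end{proof}

\begin{lemma}\label{nef}
There is a curve on $Y^\nu$ which maps birationally onto $C$. Denoting it
again by $C$, the divisor $(e/d+\kappa)H-C$ is nef.
\end{lemma}

\begin{proof}
If $m=1$, then $Q=Q_0$ is a linear space, and $C$ meets $Y^\circ$. By
Corollary~\ref{criterion}(1), $C$ is linearly equivalent to a multiple of
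$H$, necessarily $(e/d)H$. So assume that $m\ge2$.

A general projection gives a finite birational morphism from $Q$ to a
hypersurface of degree $m$ in $\PP^4$. Let $\Delta$ be the conductor divisor
on $Q$. The morphism is an isomorphism outside $\Delta$, and
$K_Q+\Delta\sim(m-5)H$. Restricting to a general curve section, we see that
$\Delta$ has degree at most $m^2$. Hence $Y\not\subset\Delta$, and on
$Y^\nu$ we have
\[
 K_{Y^\nu}+\Delta_Y\sim(d+m-5)H,
\]
where $\Delta_Y=\Delta|_{Y^\circ}$ is effective of degree at most $m^2d$.
For large $d$ we have $m^2d<n^2/96\le e$. So a curve
$\Gamma\subset Y^\nu$ of degree $H\cdot\Gamma\ge e$ is not contained in
$\Delta_Y$, and it maps birationally to its image in $X$. This gives the
first assertion. By (A) and (E), such a curve also satisfies
\begin{equation}\label{negativity}
 \Gamma^2\ge(d-2N)\,H\cdot\Gamma-(d+m-5)\,H\cdot\Gamma
 \ge-\kappa\,H\cdot\Gamma.
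\end{equation}

Now let $\Gamma\subset Y^\nu$ be any curve, and put $e'=H\cdot\Gamma$. We
must show that $C\cdot\Gamma\le(e/d+\kappa)e'$.

Suppose that $e'<e$. By the minimality of $e$, the image of $\Gamma$ in $X$
is cut out by a surface of degree $s\le e'/d$. This surface does not contain
$C$. By (C), there is a form of degree $s$ which vanishes on $\Gamma$ but
not on $C$. Hence $C\cdot\Gamma\le se\le(e/d)e'$.

Suppose that $e'\ge e$. We have $H^2=md$ on $Y^\nu$. Write
\[
 C=\frac e{md}H+\gamma,\qquad \Gamma=\frac{e'}{md}H+\gamma',
\]
with $\gamma$ and $\gamma'$ orthogonal to $H$. Applying (\ref{negativity})
to $C$ and to $\Gamma$, we get
\[
 -\gamma^2\le e^2\Bigl(\frac1{md}+\frac\kappa e\Bigr),\qquad
 -\gamma'^{\,2}\le e'^{\,2}\Bigl(\frac1{md}+\frac\kappa e\Bigr).
\]
By the Hodge index theorem and the Cauchy--Schwarz inequality,
\[
 C\cdot\Gamma=\frac{ee'}{md}+\gamma\cdot\gamma'
 \le\Bigl(\frac{2e}{md}+\kappa\Bigr)e'.
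\]
Since $m\ge2$, the lemma follows. This completes the proof of
Theorem~\ref{main}.
\end{proof}

\section{Application to subvarieties of any dimension}\label{application}

We enlarge the constants of Theorem~\ref{main} so that $c=c(N)$ is
increasing in $N$ and $c>2N$. By (A), $X$ then contains no positive
dimensional variety of degree at most $d-c$.

\begin{thm}\label{bijection}
Let $X\subset\PP^N$ be a very general hypersurface of degree $d$, where
$N\ge3$, and let $k\ge1$.
\begin{enumerate}
\item Every $k$-dimensional subvariety $Z\subset X$ of degree at most
$d(d-c)$ is cut out by a subvariety $T\subset\PP^N$.
\item For $s\le d-c$, the map $T\mapsto X\cdot T$ is a bijection from the
$(k+1)$-dimensional subvarieties of $\PP^N$ of degree $s$ to the
$k$-dimensional subvarieties of $X$ of degree $sd$.
\item If $Z$ in {\rm(1)} is smooth, then $Z=X\cap T$ as schemes.
\end{enumerate}
\end{thm}

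\begin{proof}
(1) We use induction on $k$. The case $k=1$ is Theorem~\ref{main}, and the
case $Z=X$ is trivial. So let $2\le k\le N-2$. If $A$ is a hyperplane whose
coefficients are algebraically independent over those of $f$, then
$X\cap A$ is very general in $A$. By induction, $\deg Z=sd$ with $s\le d-c$,
and for very general $A$ the variety $Z\cap A$ lies on a $k$-dimensional
variety $T_A\subset A$ of degree $s$. This condition is constructible, so it
holds for general $A$. Since $sd>s^2$, B\'ezout's theorem shows that $T_A$
is unique. Thus the $T_A$ form an algebraic family.

For a general pair $A,A'$, the varieties $T_A\cap A'$ and $T_{A'}\cap A$
have dimension $k-1$ and degree $s$. Both contain $Z\cap A\cap A'$, which
has dimension $k-2$ and degree $sd$. By B\'ezout's theorem they are equal.
Fix a general pencil $(A_t)$, and let $T$ be the $(k+1)$-dimensional variety
swept out by the $T_{A_t}$. It contains $Z$. For general $A'$, the
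irreducible variety $T\cap A'$ contains $T_{A'}\cap A_t$ for general $t$,
and so equals $T_{A'}$. Hence $\deg T=s$. It follows that $T\not\subset X$,
and $X\cdot T=Z$ by comparing degrees.

(2) Let $T$ have dimension $k+1$ and degree $s\le d-c$. Then
$T\not\subset X$. Let $Z$ be a component of $X\cap T$, and let $T'$ be any
variety which cuts out $Z$; one exists by (1). A form of degree $s$
vanishing on $T$ vanishes on $Z$. Since $s\deg T'<d\deg T'=\deg Z$, it also
vanishes on $T'$. By (C) we get $T'=T$. So $X\cdot T$ is reduced and
irreducible, and it determines $T$. Surjectivity is (1).

(3) At a point of $Z$ the cycle $X\cdot T$ has multiplicity one. Hence $T$
has multiplicity one there \cite[12.4]{Fu}, and so it is smooth there. Thus
$X\cap T$ is a generically reduced divisor in the smooth locus of $T$, and
it is reduced.
\end{proof}

The theorem carries over to hypersurface sections of other varieties, with
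no condition on their singularities or on their position relative to $X$.

\begin{cor}
Let $V\subset\PP^N$ be a closed subset defined by equations of degree less
than $d$. Every positive dimensional subvariety of $V\cap X$ of degree at
most $d(d-c)$ is cut out by a unique subvariety of $V$.
\end{cor}

\begin{proof}
A form of degree less than $d$ which vanishes on the subvariety $X\cdot T$
vanishes on $T$, by B\'ezout's theorem.
\end{proof}

\begin{rmk}
Theorem~\ref{bijection}(2) is false for $s=d$ whenever $k\le N-2$. Let $g$
be a general form of degree $d$ on a linear subspace $\PP^{k+2}$. Then the
distinct hypersurfaces $g=0$ and $g+f=0$ of this subspace have the same
intersection with $X$.
\end{rmk}

Finally, the existence statement alone fails at $s=2d$.

\begin{propose}\label{example}
If $N\ge4$ and $d\ge4$, then $X$ contains a curve of degree $2d^2$ which is
not cut out by a surface.
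\end{propose}

\begin{proof}
Let $Q=\PP^1\times\PP^2$ and $H=\cO(1,1)$. Map $Q$ to $\PP^N$ over $\Q$ by
the Segre embedding if $N\ge5$, and by its projection from a point outside
$Q$ if $N=4$. The map is finite and birational onto a threefold $Q_0$ of
degree three. The preimage $Y\subset Q$ of $X$ is a smooth surface of type
$(d,d)$, and we have an exact sequence
\[
 0\to H^0(Q,\cO(0,d))\to H^0(Y,\cO(0,d))\to H^1(Q,\cO(-d,0))\to0.
\]
The last term has dimension $d-1$. The bundle $\cO_Y(0,d)$ is base point
free and big. So a general curve $C\in|\cO_Y(0,d)|$ is smooth and
irreducible, maps birationally to its image in $X$, and is not cut on $Y$ by
a divisor of type $(0,d)$. Its degree is $2d^2$.

Suppose that the image of $C$ is cut out by a surface $S$, necessarily of
degree $2d$. The cubics containing $Q_0$ contain $S$, because
$3\cdot2d<2d^2$. Hence $S\subset Q_0$. The strict transform $\tS\subset Q$
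contains $C$, and $\tS\cdot Y=C$ by comparing degrees. The restriction
$\operatorname{Pic}(Q)\to\operatorname{Pic}(Y)$ is injective by the
Lefschetz hyperplane theorem. So $\tS$ has type $(0,d)$, contrary to the
choice of $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CP} M.~Chardin and P.~Philippon, R\'egularit\'e et interpolation,
{\em J. Algebraic Geom.} 8 (1999), 471--481; erratum, 11 (2002), 599--600.

\bibitem{CY} N.~Chen and D.~Yang, Subvarieties of low degree on general
hypersurfaces, preprint, 2025.

\bibitem{Cl} H.~Clemens, Curves on generic hypersurfaces, {\em Ann. Sci.
\'Ecole Norm. Sup.} 19 (1986), 629--636.

\bibitem{Ein} L.~Ein, Subvarieties of generic complete intersections,
{\em Invent. Math.} 94 (1988), 163--169.

\bibitem{Fu} W.~Fulton, {\em Intersection Theory}, Springer, 1984.

\bibitem{Go} G.~Gotzmann, Eine Bedingung f\"ur die Flachheit und das
Hilbertpolynom eines graduierten Ringes, {\em Math. Z.} 158 (1978), 61--70.

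\bibitem{Gr} M.~Green, A new proof of the explicit Noether--Lefschetz
theorem, {\em J. Differential Geom.} 27 (1988), 155--159.

\bibitem{GH} P.~Griffiths and J.~Harris, On the Noether--Lefschetz theorem
and some remarks on codimension-two cycles, {\em Math. Ann.} 271 (1985),
31--51.

\bibitem{HM} H.~Hironaka and H.~Matsumura, Formal functions and formal
embeddings, {\em J. Math. Soc. Japan} 20 (1968), 52--82.

\bibitem{HKM} Y.~Huang, B.~Kadets and O.~Martin, Low degree subvarieties of
universal hypersurfaces, preprint, 2025.

\bibitem{Jo} K.~Joshi, A Noether--Lefschetz theorem and applications,
{\em J. Algebraic Geom.} 4 (1995), 105--135.

\bibitem{La} R.~Lazarsfeld, {\em Positivity in Algebraic Geometry I, II},
Springer, 2004.

\bibitem{MRR} N.~Mohan Kumar, A.~P.~Rao and G.~V.~Ravindra, On codimension
two subvarieties in hypersurfaces, in {\em Motives and Algebraic Cycles},
Fields Inst. Commun. 56, 2009, 167--174.

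\bibitem{RS} G.~V.~Ravindra and V.~Srinivas, The Noether--Lefschetz theorem
for the divisor class group, {\em J. Algebra} 322 (2009), 3373--3391.

\bibitem{Sa} F.~Sakai, Weil divisors on normal surfaces, {\em Duke Math. J.}
51 (1984), 877--887.

\bibitem{Vo} C.~Voisin, Sur une conjecture de Griffiths et Harris, in
{\em Algebraic Curves and Projective Geometry (Trento, 1988)}, Lecture Notes
in Math. 1389, Springer, 1989, 270--275.

\bibitem{Wu} X.~Wu, On a conjecture of Griffiths--Harris generalizing the
Noether--Lefschetz theorem, {\em Duke Math. J.} 60 (1990), 465--472.

\end{thebibliography}

\end{document}
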